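\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\dn}{{\downarrow}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1:} #2\par\medskip}

\title{One-relation monoids with neither side a prefix or suffix of the other have decidable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the word problem is decidable in every monoid $\langle\Sigma\mid u=v\rangle$ in which neither of $u,v$ is a prefix or a suffix of the other. In particular this solves the word problem for the relations $bUa=aVa$ of Adian and Oganesian, except those in which one side is a suffix of the other. The main step is an algorithm for left divisibility.
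\end{abstract}

\section{Introduction}

The word problem for a monoid $\langle\Sigma\mid u=v\rangle$ asks for an algorithm deciding whether two words represent the same element. Whether such an algorithm always exists is a question going back to Thue's work of 1914; see the survey of Nyberg-Brodda~\cite{NB}. Adian and Oganesian~\cite{AO78,AO87} reduced it to the two families
\[\langle a,b\mid bUa=aVa\rangle\qquad\text{and}\qquad\langle a,b\mid bUa=a\rangle .\]
In these monoids it is enough to decide left divisibility. Adian~\cite{A76} gave a procedure which confirms divisibility when it holds. It may run forever when divisibility fails, and the difficulty is to recognise this.

In this note we prove that left divisibility is decidable whenever $u$ and $v$ begin with different letters and neither is a suffix of the other. As an application we solve the word problem for every one-relation monoid in which neither side is a prefix or a suffix of the other. The algorithms are uniform in the presentation.

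This falls short of a solution for all one-relation monoids. We do not treat those relations in the two families above in which one side is a suffix of the other, and these include the whole of the second family.

The word problem for one-relator groups was solved by Magnus~\cite{Ma}. Adian~\cite{A66} used this to deal with relations having an empty side, and with those whose sides differ in both their first and their last letters. Lallement~\cite{La} dealt with those in which one side is both a prefix and a suffix of the other. Within the two families only special cases were known, mostly defined by conditions on lengths and overlaps. Sarkisian's solution of the divisibility problem for cycle-free presentations, which would cover the cancellative instances of our theorem, has a gap; see \cite[\S4--5]{NB}.

We prove that an infinite run of Adian's procedure follows a periodic path and is witnessed by a finite graph. This is analogous to Fenley's theorem~\cite{Fe} that branching leaves of Anosov flows in dimension three are periodic. To prove it we let the monoid act on a tree and adapt the count of branch points due to Gaboriau and Levitt~\cite{GL}. Their count works for free groups, and we reach free groups using towers of cyclic covers, in the manner of Magnus and Howie~\cite{Ho}.

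\section{The monoid}

In the following $\Sigma$ is an alphabet with $n$ letters and $M=\langle\Sigma\mid u=v\rangle$, where $u=u's$ and $v=v's$. The word $u'$ begins with $a$, the word $v'$ begins with $b\neq a$, and their last letters differ. The word $s$ may be empty.

We use $X$ to denote the presentation complex of the group $G=\langle\Sigma\mid u'v'^{-1}\rangle$. The relator is cyclically reduced and is not a proper power, so $G$ is torsion-free. No proper non-empty cyclic subword of the relator is trivial in $G$~\cite{We}. The monoid $\langle\Sigma\mid u'=v'\rangle$ embeds in $G$~\cite{A66}, and so
\begin{equation}\label{pos}
\text{no non-empty positive word is trivial in }G.
\end{equation}

We say that $p$ \emph{divides} $q$ if $q\in pM$, and that two elements are \emph{compatible} if they divide a common element. Only the empty word represents $1$.

A \emph{derivation} is a sequence of applications of the relation, and $d(P,Q)$ is the least length of one from the word $P$ to the word $Q$ (possibly $\infty$). Two steps form a \emph{dipole} if the later undoes the earlier on the same occurrence of $u$ or $v$, and no step in between touches that occurrence. Deleting a dipole leaves a derivation with the same ends.

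\begin{dfn}
A directed graph labelled by $\Sigma$ is \emph{closed} if the edges leaving each vertex have distinct labels and, whenever both $a$ and $b$ occur among them, $u$ and $v$ can be read from that vertex and lead to the same vertex.
\end{dfn}

The first lemma collects standard arguments of Adian; part (2) is the word reversing of Dehornoy~\cite{De}.

\begin{lem}\label{words}
\begin{enumerate}
\item A non-empty derivation from a word to itself contains a dipole. The monoid $M$ is left cancellative, $aM\cap bM=uM$, and no other two distinct letters are compatible.
\item For compatible words $P,Q$ there are words $P^*,Q^*$ such that for all $R,R'$ some $Z$ satisfies
\[d(R,P^*Z)+d(PP^*,QQ^*)+d(Q^*Z,R')\leqslant d(PR,QR').\]
Thus $PP^*$ is a least common multiple $P\vee Q$. If $P=Q$ in $M$ then $d(P,Q)\leqslant d(PR,QR)$ for all $R$.
\item If compatible words $P,Q$ can be read from a vertex of a closed graph, then so can $PP^*$ and $QQ^*$, and they lead to the same vertex.
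\end{enumerate}
\end{lem}
\begin{proof}
We show by induction on length that a derivation without dipoles has at most one step involving the first letter. Between two consecutive such steps lies a shorter derivation, say from $vZ$ to $vZ'$. Deleting the letters of $v$ one by one and using the inductive hypothesis, we see that it does not touch $v$. So the two steps form a dipole. This gives (1), and also $d(xP,xQ)=d(P,Q)$ for every letter $x$.

For (2) and (3) we induct on the least value of $d(PR,QR')$, and then on $|P|+|Q|$. The case of an empty word is clear, and a common first letter can be deleted. Otherwise write $P=aP_1$, $Q=bQ_1$, $u=aU$ and $v=bV$. For some $Z$ we have
\[d(PR,QR')=d(P_1R,UZ)+1+d(VZ,Q_1R').\]
The inductive hypothesis gives $P_1P_1^*=UU^*$ and $VV^*=Q_1Q_1^*$. The two resulting inequalities show that it also applies to $U^*,V^*$, giving $U^*T=V^*T'$. Put $P^*=P_1^*T$ and $Q^*=Q_1^*T'$, and add the three inequalities. Part (3) follows from the same three applications. Finally, if $P=Q$ in $M$, then taking $R,R'$ empty shows that $P^*,Q^*$ are empty.
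\end{proof}

\begin{dfn}
A left $M$-set $S$ is \emph{exact} if every element of $M$ acts injectively, and $pS\cap qS$ is $(p\vee q)S$ for compatible $p,q$ and is empty otherwise.

The complex $X(S)$ has vertex set $S$. For each $\sigma\in S$ it has an edge labelled $x$ from $x\sigma$ to $\sigma$ for every $x\in\Sigma$, and a 2-cell bounded by the paths $u',v'$ from $u\sigma$ to $s\sigma$.
\end{dfn}

The complex $X(S)$ immerses in $X$. For complexes $W,Z$ immersed in $X$ we write $Z_W$ for their fibre product, and we put $W(S)=X(S)_W$. The cells of $W(S)$ are the pairs $(c,\sigma)$ with $c$ a cell of $W$. Passing to a face multiplies $\sigma$ on the left by an element of $M$.

\begin{lem}\label{cover}
Let $S$ be exact, let $\sigma\in S$, and put $A_\sigma=\{p\mid\sigma\in pS\}$. The universal cover of the component of $\sigma$ in $X(S)$ is the direct limit of copies of $X(M)$ indexed by $A_\sigma$. Here the copy indexed by $p$ maps to the one indexed by $pz$ via $q\mapsto qz$, and to $X(S)$ via $q\mapsto q(p^{-1}\sigma)$.

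In particular every loop at $\sigma$ is homotopic to some $pq^{-1}$ with $p^{-1}\sigma=q^{-1}\sigma$, and it is trivial if and only if $pz=qz\in A_\sigma$ for some $z$.
\end{lem}
\begin{proof}
The complex $X(M)$ is simply connected, since any two directed paths from a vertex to $1$ are related by a derivation. So the limit is simply connected, and it immerses in $X(S)$. If $q(p^{-1}\sigma)\in rS$, write $q\vee r=qz$. By exactness $pz\in A_\sigma$, and in that copy $q$ has become a multiple of $r$. Hence all incident edges and 2-cells lift.
\end{proof}

The next lemma controls the failure of right cancellativity. Relative homology of a map refers to its mapping cylinder.

\begin{lem}\label{fold}
Let $Y$ be a finite subcomplex of $W(M)$, let $m$ be a word, and let $Ym$ be the image of $Y$ under $(c,p)\mapsto(c,pm)$. If $H_1(Ym,Y;\Q)=0$ then $Y\to Ym$ is injective.
\end{lem}
\begin{proof}
If $s$ is empty then $M$ is right cancellative by symmetry. So let $u=u_1z$ and $v=v_1z$, with $z$ a letter. For each identified pair $(c,p),(c,q)$ minimise $d(Pm,Qm)$ over words $P,Q$ for $p,q$, and let $N$ be the largest of these minima. We induct on $(N,|m|)$.

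Suppose that $m=m'x$, with $x$ a letter and $m'$ non-empty. As $Y\to Ym'$ is onto, $H_1(Ym,Ym')=0$. The inductive hypothesis shows that $Ym'\cong Ym$. By Lemma~\ref{words}(2) it then applies to $Y\to Ym'$, and we are done. So $m$ is a letter. Letters other than $z$ can be cancelled on the right, so we may take $m=z$.

Let $\Gamma$ be the graph with vertex set $M$ and an edge from $pu_1$ to $pv_1$ for each $p\in M$. In a derivation from $Pz$ to $Qz$, the steps involving the last letter trace a path in $\Gamma$ from $p$ to $q$, and every path arises in this way. If the path does not backtrack then no dipole involves these steps, so deleting dipoles leaves it unchanged. By Lemma~\ref{words}(1), $\Gamma$ is a forest. Note that $M$ acts on $\Gamma$ by embeddings.

For each cell of $Yz$, its preimage in $Y$ spans a finite subtree of $\Gamma$. The vertices of these trees form a subcomplex $Y^0\supseteq Y$ of $W(M)$, and their edges form a subcomplex $Y^1$. Glue $Y^1\times[0,1]$ to $Y^0$ using right multiplication by $u_1$ and $v_1$. The resulting space $E$ maps to $Yz$ with the trees as fibres, so $H_0(E,Y)=H_1(E,Y)=0$.

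Consider the graph whose vertices and edges are the components of $Y^0$ and $Y^1$. By the above it is a forest, and each of its components has exactly one vertex meeting $Y$. Suppose that $Y\to Yz$ is not injective. Then the forest has a leaf $C^0$ disjoint from $Y$. Let $C^1$ be the adjacent edge, attached by $u_1$, say. Every cell of $C^0$ has valence at least two in its tree, so $C^0=C^1u_1$ and $C^1\to C^0$ is not injective.

Let $E'$ be $E$ without $C^0$ and the adjacent open cylinder. Then $H_0(E',Y)=0$, and hence $H_1(C^0,C^1)=H_1(E,E')=0$. Two identified cells of $C^1$ are adjacent edges $p',p''$ on the geodesic between two identified cells of $Y$. A derivation of length at most $N$ crosses both edges, and so contains a shorter derivation from $P'u$ to $P''u$, for some words $P',P''$ representing $p',p''$. By Lemma~\ref{words}(2) the inductive hypothesis applies to $C^1\to C^1u_1$. This is a contradiction.
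\end{proof}

\section{The tree}

A \emph{filter} is a non-empty subset of $M$ which is closed under taking divisors and contains a common multiple of any two of its elements. We write $\dn m$ for the \emph{principal} filter of divisors of $m$, $\Omega$ for the set of filters, and $\Omega_m$ for the set of those containing $m$. Multiplying by $m$ and then taking divisors is a bijection $\Omega\to\Omega_m$. This makes $\Omega$ an exact $M$-set.

\begin{dfn}
An \emph{exit} of a closed graph is a pair $(p,x)$ such that no edge labelled $x$ leaves the vertex $p$. Suppose that $\{x,y\}=\{a,b\}$ and that a $y$-edge leaves $p$. Read from $p$ the side of the relation beginning with $y$. If the reading fails, the exit at which it fails is the \emph{successor} of $(p,x)$.
\end{dfn}

Taking successors is Adian's prefix decomposition~\cite{A76}. Call $N\subseteq M$ \emph{closed} if it contains $1$, is closed under divisors, and contains $pu$ whenever it contains $pa$ and $pb$. Filters are closed. We regard $N$ as a subgraph of the right Cayley graph. The reading above then always fails, since $px$ divides $pu$. We call $p$ the \emph{start} of the exit $(p,x)$, and $px$ its \emph{end}.

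Identify each exit of $N$ with its successor, and identify $(p,a)$ with $(p,b)$ when both are exits. The classes are the \emph{tracks} of $N$. A track is \emph{finite} or \emph{infinite} according as its sequences of successors are.

A word for an element outside $N$ leaves $N$ by some exit, and applying the relation does not change the track of that exit. So $M\smallsetminus N$ is partitioned into right ideals $I_\tau$, each generated by the ends of the exits in a track $\tau$. Each $I_\tau$ is \emph{connected}: any two of its elements are joined by a chain in $I_\tau$ whose consecutive terms are comparable under divisibility.

The \emph{base} $A_\tau$ is the filter generated by the starts of the exits in $\tau$. It is principal if and only if $\tau$ is finite. If $N'\supseteq A_\tau$ is closed and disjoint from $I_\tau$, then $\tau$ is also a track of $N'$. Indeed the exits in $\tau$ keep their successors. Conversely, if an exit $(p,x)$ of $N'$ has its successor in $\tau$, then $py\in A_\tau$ and $pu\in I_\tau$, so $(p,x)$ is an exit of $N$.

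We may therefore speak of the set $\T$ of all tracks. Let $U_\tau$ be the set of filters meeting $I_\tau$. For a filter $A$ we have the following.
\begin{enumerate}
\item[(T1)] Each filter $\omega\not\subseteq A$ lies in $U_\tau$ for exactly one track $\tau$ of $A$, and then $\omega\cap A\subseteq A_\tau$.
\item[(T2)] If $A\supseteq A_\tau$ and $A\notin U_\tau$, then $\tau$ is a track of $A$.
\item[(T3)] If $A$ contains the end of an exit and the start of one of its iterated successors, then it contains the end of that successor.
\end{enumerate}
The first half of (T1) holds because the $I_\tau$ are disjoint right ideals, and the second follows by applying the first to $A_\tau$. We have just proved (T2), and (T3) holds because $A$ is closed.

Left multiplication preserves exits and successors. It makes $\T$ an exact $M$-set, in which $\tau\in m\T$ if and only if $m\in A_\tau$. We have $A_{m\tau}=mA_\tau$ and $U_{m\tau}\cap\Omega_m=mU_\tau$.

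Let $p_0,p_1,\dots$ be the starts of a sequence of successors in $\tau$. We call $\tau$ \emph{periodic} if it is infinite and $p_i^{-1}\tau=p_j^{-1}\tau$ for some $i\neq j$. An infinite track has at most one exit starting at $1$, so the words read between successors are then eventually periodic.

Any two sequences of successors in $\tau$ eventually have the same starts. By Lemma~\ref{cover} every loop at $\tau$ is therefore homotopic to some $p_ip_j^{-1}$. So $\pi_1(X(\T),\tau)$ is trivial if $\tau$ is not periodic, and is otherwise generated by a conjugate of a non-empty positive word. In both cases it injects into $G$, by~\eqref{pos}.

Call $\tau$ \emph{live} if some filter in $U_\tau$ contains $A_\tau$. We choose such a filter $\pi(\tau)$ for each live $\tau$, so that $\pi(m\tau)=m\pi(\tau)$. On a non-periodic orbit one value may be prescribed freely, since $q\tau=q'\tau$ implies $qz=q'z$ for some $z\in A_\tau$. The finite tracks form $n-1$ orbits, represented by the tracks of $\dn1$ containing $(1,x)$ with $x\neq a$. To these we assign $\dn x$.

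A periodic orbit contains a track $\tau$ with an exit $(1,x)$ and a least period $g$, so that $g\tau=\tau$ and $(g,x)$ is an iterated successor of $(1,x)$. Here we need a value fixed by $g$. If $\tau$ is live then by (T3) some $g^kx$, and hence $x$, is compatible with all of $A_\tau$. The least filter $B$ containing $A_\tau$ and $x$ satisfies $gB\subseteq B$, and we put $\pi(\tau)=\bigcup_k g^{-k}B$.

\begin{dfn}
The \emph{route} from a filter $\omega$ to a filter $A$ is the following transfinite sequence. It starts at $\omega$ and stops on reaching $A$.
\begin{itemize}
\item A term not contained in $A$ lies in $U_\tau$ for a track $\tau$ of $A$. We \emph{descend} to $A_\tau$.
\item A term $B\subsetneq A$ has a track $\tau$ with $A\in U_\tau$. By (T1) it is based at $B$ and live. We \emph{jump} to $\pi(\tau)$.
\item At a limit stage we take the union of the earlier terms contained in $A$.
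\end{itemize}
The terms contained in $A$ increase strictly, by (T1), so the route does reach $A$.

Two filters other than $A$ lie in the same \emph{direction} at $A$ if their routes end with descents along the same track, or end with jumps along the same track, or end at limit stages and share an earlier term. We call such directions \emph{outgoing}, \emph{incoming} and \emph{limit} respectively, and write $d_A(\omega)$ for the direction containing $\omega$.
\end{dfn}

Let $B\subseteq C$ be a term of the route from $\omega$ to $C$. A filter $A\supseteq B$ lies in the same $U_\tau$ as $C$ at every proper subfilter of $B$. So (T2) gives
\begin{enumerate}
\item[(R)] If $A=B$, or if $A\supseteq B$ and $B$ occurs at a limit stage, then the route from $\omega$ to $A$ agrees with the route to $C$ as far as $B$.
\end{enumerate}
In particular, if $B\neq C$ then $\omega\notin d_B(C)$, since the route descends only along tracks $\tau$ with $C\notin U_\tau$.

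\begin{lem}\label{pretree}
Let $A$ be a filter.
\begin{enumerate}
\item If $m\notin A$ then $\Omega_m$ lies in one direction at $A$.
\item A segment of any route lies in one direction at $A$, provided that $A$ is not one of its terms and $A\notin U_\tau$ whenever it descends along $\tau$.
\item If $B\neq A$ and $\omega\notin d_A(B)$, then $\omega\in d_B(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate. For (2), suppose first that $A\notin U_\tau$ and $A\neq A_\tau$. As $I_\tau$ is connected, $U_\tau$ lies in one direction. This direction contains $A_\tau$. If $A_\tau\subseteq A$ this follows from (T2), and otherwise we apply (1) to the start, outside $A$, of an exit in $\tau$. This deals with descents, and with jumps along tracks such that $A\notin U_\tau$.

A jump along $\tau$ with $A\in U_\tau$ is a step of a route to $A$ if $A_\tau\subseteq A$, and is covered by (1) otherwise. Likewise a limit term $B$ lies in the same direction as cofinally many earlier terms, by (R) if $B\subseteq A$ and by (1) otherwise.

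For (3), consider the route from $\omega$ to $A$. Its terms before $A$, and the sets $U_\tau$ from which it descends, lie in $d_A(\omega)$. So (2) applies to it at $B$.
\end{proof}

Say that $A$ is \emph{between} two filters if they lie in different directions at $A$. By (3) this makes $\Omega$ a pretree in the sense of~\cite{Bo}, and by (1) each $\Omega_m$ is convex. Multiplication by $m$ carries routes to routes, so it is an isomorphism of pretrees $\Omega\to\Omega_m$.

\begin{lem}\label{sep}
If $m$ and $m'$ are incompatible, then $\Omega_m$ and $\Omega_{m'}$ lie in different directions at some filter.
\end{lem}
\begin{proof}
We first claim that a connected right ideal $J$ meeting $paM$ and $pbM$ also meets $puM$. Suppose not; then $J$ misses $\dn p$ as well. Form the tracks of $\dn p$, but without identifying $(p,a)$ and $(p,b)$. The class by which a word leaves $\dn p$ is still well defined on elements outside $\dn p\cup puM$, so it is constant on $J$. But it differs on multiples of $pa$ and of $pb$, which proves the claim.

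Let $J$ be the connected component of $m'$ in the right ideal of elements incompatible with $m$. Let $N$ be the set of elements which have a multiple in $J$ and a multiple in $mM$. By the claim $N$ is closed, and it contains neither $m$ nor $m'$.

Let $\tau$ be the track of $N$ with $m'\in I_\tau$. An element outside $N$ with a multiple in $J$ belongs to $J$. Hence $I_\tau\subseteq J$, and $m$ leaves $A_\tau$ by some track $\tau'\neq\tau$. Since $A_\tau\subseteq N$, some filter contains both $A_\tau$ and $m$, so $\tau'$ is based at $A_\tau$ by (T1). Thus $\tau$ and $\tau'$ give the required directions.
\end{proof}

\begin{lem}\label{median}
Any three filters have a median. For every $\omega\notin\Omega_m$ there is a \emph{gate}, that is a filter $A\in\Omega_m$ such that $d_A(\omega)$ misses $\Omega_m$.
\end{lem}
\begin{proof}
If either statement fails, we obtain $m\in M$ and a direction $\mu(A)$ at every filter $A$ such that
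\begin{itemize}
\item $\Omega_m\subseteq\mu(A)$ for all $A\notin\Omega_m$;
\item for each $C\in\Omega_m$ some finite set $\Phi\subseteq\mu(C)$ meets every $\mu(A)$.
\end{itemize}
For three filters without a median, take $m=1$ and let $\mu(A)$ be the direction containing at least two of them. If there is no gate, put $\mu(A)=d_A(\omega)$ for $A\in\Omega_m$, and let $\Phi$ consist of $\omega$ and a point of $\mu(C)\cap\Omega_m$.

Call $p$ \emph{central} if $\Omega_p\subseteq\mu(A)$ for all $A\notin\Omega_p$. Central elements are pairwise compatible by Lemma~\ref{sep}, and their divisors and least common multiples are central. So they form a filter $C\in\Omega_m$. Let $\Phi$ be the corresponding finite set.

Suppose that $\mu(C)$ is not outgoing. Then the routes from $\Phi$ to $C$ share a term $B\subsetneq C$, so $\Phi$ misses $d_B(C)$. But $C\smallsetminus B$ contains a central element, and so $\mu(B)=d_B(C)$. This is a contradiction.

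So $\mu(C)$ is given by a track $\tau$ based at $C$. For $\varphi\in\Phi$, the penultimate term $\varphi'$ of its route contains the end of an exit in $\tau$. Follow the successors of these exits to a common start $p\in C$, so far along that $p$ lies in no proper subfilter of $C$ occurring on these routes. We arrive either at a single exit $(p,x)$, or at the two exits $(p,a),(p,b)$.

Let $A$ contain $p$ but no end of these final exits. By (T3) it contains no end of the earlier ones. So all the $\varphi'$ lie in the same direction at $A$ as the sets $\Omega_{px}$ of the final exits. By (T1) and the choice of $p$, Lemma~\ref{pretree}(2) puts each $\varphi$ in that direction too. Hence the direction is $\mu(A)$.

If there is a single final exit, this shows that $px$ is central, which is absurd. Otherwise, as $pa$ is not central, there is $A\in\Omega_p\smallsetminus\Omega_{pa}$ with $\Omega_{pa}\not\subseteq\mu(A)$, and by the above $A\in\Omega_{pb}$. Similarly there is $A'\in\Omega_{pa}\smallsetminus\Omega_{pb}$ with $\Omega_{pb}\not\subseteq\mu(A')$. Then $A'\notin\mu(A)$ and $A\notin\mu(A')$. By Lemma~\ref{pretree}(3) these two directions are disjoint, contrary to the second property of $\mu$.
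\end{proof}

So $\Omega$ is a median pretree. The convex hull $K$ of a finite set is a \emph{finite subtree}: a finite tree whose edges are linearly ordered sets. The \emph{degree} of $\omega\in K$ is the number of directions at $\omega$ meeting $K$. Almost all degrees equal $2$, and
\begin{equation}\label{euler}
\sum_{\omega\in K}(\deg\omega-2)=-2 .
\end{equation}
If $K$ meets $\Omega_m$, then $K\cap\Omega_m$ is again a finite subtree, because gates exist.

Let $\D$ be the set of all directions at all filters. It is an exact $M$-set, with a natural map to $\Omega$. The incoming directions form a copy of the set of live tracks, on which this map is $\pi$. An outgoing or limit direction at $A$ lies in $m\D$ exactly when $m\in A$. So on these directions $X(\D)\to X(\Omega)$ is a covering map.

\begin{lem}\label{small}
Every component of $X(\D)$ has metabelian fundamental group.
\end{lem}
\begin{proof}
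For outgoing and incoming directions the group is cyclic. A loop $pq^{-1}$ at a limit direction carries a tail of a route in that direction to another tail, preserving the order. By Cantor's normal form, the germs of isomorphisms between tails of a limit ordinal form a cyclic group. Finitely many loops with trivial germ all fix the track $\tau$ of a sufficiently late jump. By Lemma~\ref{cover} they generate a quotient of a subgroup of $\pi_1(X(\T),\tau)$. So the kernel of the map to germs is locally cyclic.
\end{proof}

\section{The towers}

A complex is \emph{staggered} if its edges and its 2-cells are linearly ordered, so that the greatest edge $e_\alpha$ and the least edge of a 2-cell $\alpha$ both increase strictly with $\alpha$.

We use a theorem of Howie~\cite{Ho}; see also~\cite{HW}. A finite connected staggered complex with no proper powers and no connected infinite cyclic cover collapses across its greatest 2-cell $\alpha$ from the edge $e_\alpha$. Lifting a diagram to the top of a maximal tower gives the usual consequence:
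\begin{enumerate}
\item[(H)] If $\alpha$ is the greatest 2-cell occurring in a reduced disc diagram over a staggered complex with no proper powers, then $e_\alpha$ occurs on the boundary of the diagram.
\end{enumerate}

Let $W$ be a finite staggered complex immersed in $X$. An integral 1-cocycle defines a possibly disconnected cover $\widehat W$ with deck transformation $t$. We stagger $\widehat W$ by comparing images in $W$ first, and levels second. Reversing the order of the levels gives another staggering.

We choose a finite subcomplex $W_0\subseteq\widehat W$ with two properties. The lifts in $W_0$ of each cell of $W$ form a non-empty interval of levels. A lift of a 2-cell $\alpha$ belongs to $W_0$ whenever all its edges over $e_\alpha$ do. To obtain it, choose long enough intervals for the edges in decreasing order, and then for the vertices. The \emph{windows} $W_m=W_0\cup tW_0\cup\dots\cup t^mW_0$ have the same properties.

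Write $|W|$ for the number of vertices of $W$, and $\partial W$ for the set of vertices at which $W\to X$ is not a local isomorphism. Then
\begin{equation}\label{growth}
|W_m|=m|W|+O(1),\qquad|\partial W_m|\leqslant m|\partial W|+O(1).
\end{equation}
A \emph{tower} is a sequence $X=W^0,W^1,\dots$ in which each term is a window over the previous one.

\begin{lem}\label{inj}
Let $W$ be a term of a tower and let $Z$ be immersed in $X$. A path in $Z_W$ whose image in $Z$ is a null-homotopic loop is itself a null-homotopic loop.
\end{lem}
\begin{proof}
It suffices to show that $Z_{W_m}$ is $\pi_1$-injective in $Z_{\widehat W}$. A minimal diagram for a loop in $Z_{W_m}$ is reduced over $\widehat W$. Suppose that one of its regions lies outside $W_m$, and choose such a region whose image $\alpha$ in $W$ is greatest. By symmetry we may assume that its level is too high.

Take its component in the union of the regions over cells $\leqslant\alpha$, and fill in the holes. The boundary edges of this subdiagram lie in $W_m$, and over edges $\leqslant e_\alpha$. By (H) its greatest cell is a lift of $\alpha$ whose greatest edge is in $W_m$. But this lift is at least as high as our region, a contradiction.
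\end{proof}

Call a 2-cell \emph{embedded} if its boundary is an embedded cycle.

\begin{lem}\label{tower}
Suppose that in an infinite tower every class in every $H^1(W^i;\Q)$ pulls back to zero in some later term. Then all 2-cells of $W^i$ are embedded for large $i$.
\end{lem}
\begin{proof}
We use rational coefficients. The condition $H_2=0$ passes to subcomplexes of 2-complexes. It also passes to infinite cyclic covers~\cite{Ad}, since a non-zero 2-cycle in the cover can be divided by $t-1$ until its projection is non-zero.

We first show that $H_2(W^i)=0$ for large $i$. Let $\mathbb F$ be the free group on $\Sigma$, and let the relator lie in $\mathbb F^{(k)}\smallsetminus\mathbb F^{(k+1)}$. The group ring of $\mathbb F/\mathbb F^{(k)}$ is a domain, so the corresponding cover $X'$ of $X$ has $H_2=0$. Hence so has $X'_{W^i}$. The derived quotients of $\mathbb F$ are torsion-free, so by hypothesis $W^i$ eventually lifts to $X'$, and then it embeds in $X'_{W^i}$.

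A \emph{thread} is a sequence of subcomplexes $Z^i\subseteq W^i$, each mapping onto the previous one, such that every class in every $H^1(Z^i)$ dies in a later term. Call it \emph{bad} if every $Z^i$ has a 2-cell which is not embedded.

A thread is bad whenever some loop which is essential in $X$ lifts compatibly to all its terms. Otherwise some $Z^i$ collapses to a graph, being staggered, and the loop lies in every term of the derived series of a free group.

If the lemma fails, then the eventual images of the later terms in each $W^i$ form a bad thread. The terms are finite, so the intersection of a chain of bad threads is a bad thread. We may thus take a minimal bad thread $(Z^i)$.

Consider the triples $(i,\alpha,e)$ where $H_2(Z^i)=0$, and $e$ is an edge of the 2-cell $\alpha$ and of no other 2-cell of $Z^i$. The greatest 2-cell gives an example. Choose one for which the image $\Gamma$ of the boundary of $\alpha$ has as many vertices as possible.

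Then the boundary image of every lift of $\alpha$ in the thread is a copy of $\Gamma$. Indeed, consider the first term in which this fails, for the lifts of some cell $\beta$ of the preceding term. The edge of $\beta$ over $e$ lies in no other 2-cell. So the highest lift of $\beta$, together with its highest edge over $e$, contradicts our choice.

Let $Z'^j$, for $j\geqslant i$, be obtained from $Z^j$ by removing all lifts of $\alpha$ and $e$. There are two cases.

Suppose that $e$ has non-zero exponent sum in $\alpha$. Every cocycle on $Z'^j$ extends to $Z^j$, so the $Z'^j$ determine a smaller thread. If $\alpha$ is embedded, this thread is clearly bad. If not, $\Gamma\smallsetminus e$ contains a loop essential in $X$. For otherwise, $G$ being torsion-free, all loops in $\Gamma$ would be inessential, contrary to~\cite{We}. So the thread is again bad, which contradicts minimality.

Suppose now that the exponent sum is zero. The cocycle dual to $e$ pulls back to a coboundary $\delta h$ on some $Z^k$, with $h$ integral. In particular $e$ separates $\Gamma$. Write $\partial\alpha=z_0+z_1$, where $z_0$ and $z_1$ are cycles on the initial and terminal sides of $e$.

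As $H_2(Z^i)=0$, one of them is non-zero in $H_1(Z'^i)$. Reversing $e$ if necessary, let it be $z_0$. Attaching a 2-cell to $Z'^i$ along a loop in $\Gamma\smallsetminus e$ representing $z_0$ keeps $H_2=0$, and this cell lifts along with $\alpha$. So the copies of $z_0$ in the lifts of $\alpha$ are linearly independent in each $H_1(Z'^j)$.

The function $h$ is constant on the components of $Z'^j$ for $j\geqslant k$. Let $h_0$ be its largest value on the terminal side of a lift of $\alpha$, and let $Z''^j$ be the part of $Z'^j$ where $h=h_0$. A cocycle on $Z''^j$ extends to $Z^j$. Take it to be zero on the lifts of $e$ and where $h>h_0$. Then proceed downwards in $h$, using linear independence to prescribe its values on the copies of $z_0$.

So the $Z''^j$ determine a smaller thread. The terminal side of $\Gamma$ lifts to all its terms and carries a closed proper subword of the relator. The thread is therefore bad, and we again contradict minimality.
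\end{proof}

We fix a computable rule for building towers. Choose a basis of $H^1(W;\Z)$, use the pull-backs of its elements one after another, and repeat; if the basis is empty, use the zero cocycle. The window size $m$ is arbitrary at each stage. We stop when all 2-cells are embedded. The complexes so obtained from $X$ are the \emph{positions}, and those at which we stop are \emph{final}.

By Lemma~\ref{tower} every sequence of choices stops. So a statement holds for $X$ if it holds for final positions, and holds for $W$ whenever it holds for all the $W_m$. We call this \emph{induction over positions}.

\section{The result}

Let $W$ be a final position, and let $Z$ be immersed in $X$. Removing each 2-cell of $Z_W$ together with its greatest edge, in decreasing order, collapses $Z_W$ to a graph. Call a subcomplex \emph{saturated} if it contains every 2-cell whose greatest edge it contains. Such a subcomplex collapses to a subgraph, so by Lemma~\ref{inj} it is $\pi_1$-injective in $Z$. The saturation of a finite subcomplex is finite.

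Fix $\ell>\max(|u|,|v|)$. A \emph{seed} is a vertex or edge $(c,\dn p)$ of $W(\Omega)$, with $p$ a word of length at most $\ell$. A vertex of $W$ is \emph{deep} if its distance from $\partial W$ exceeds $\ell+1$. Fix also a finite saturated subcomplex $Z\subseteq W(\Omega)$, possibly empty, with no simply connected component.

We assign a finite subtree $K_c\subseteq\Omega$ to each cell $c$ of $W$, going through the edges in decreasing order.
\begin{itemize}
\item The tree $K_e$ is the hull of the seeds and cells of $Z$ over $e$, and of the images of the $K_\beta$ for the 2-cells $\beta$ containing $e$ with $e_\beta>e$.
\item If $e=e_\alpha$ and the corresponding face map is multiplication by $q$, then $K_\alpha=q^{-1}(K_e\cap\Omega_q)$.
\item For a vertex $y$, the tree $K_y$ is the hull of the seeds and cells of $Z$ over $y$, and of the images of the adjacent $K_e$.
\end{itemize}
Each $K_c$ contains $\dn1$ and $\dn b$, so all degrees are positive.

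The points of the $K_c$ form a saturated subcomplex $\overline Y\subseteq W(\Omega)$. The directions at these points which meet $K_c$ form a subcomplex $\overline D\subseteq W(\D)$. It is also saturated: by taking a median, a direction at a point of $K_e\cap\Omega_q$ which meets both sets meets their intersection.

Choose a finite saturated $Y\subseteq\overline Y$ containing $Z$, the seeds and all cells of degree other than $2$, and having at most one component in each component of $\overline Y$. For each component $Y_i$ let $D_i$ be its preimage in $\overline D$, and put
\[\kappa_i=\chi(D_i)-2\chi(Y_i).\]
The components of $D_i$ collapse to graphs. By Lemma~\ref{small} they have rank at most one, so $\chi(D_i)$ is the number of simply connected ones.

The principal filters form a simply connected component of $X(\Omega)$. By Lemma~\ref{inj} the vertices $(y,\dn1)$ therefore lie in distinct and simply connected $Y_i$. The \emph{excess} of $Y_i$ is $\kappa_i-2(n-2)$ if $Y_i$ contains such a vertex with $y\notin\partial W$, and is $\kappa_i$ otherwise.

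\begin{lem}\label{count}
The sum of the positive excesses is at most $c\,|\partial W|$, where $c$ depends only on $\ell$ and the presentation.
\end{lem}
\begin{proof}
By \eqref{euler} we have
\[\sum\kappa_i=-2\chi(W)\leqslant2(n-2)|W|+2|\partial W|.\]
So the sum of all the excesses is $O(|\partial W|)$, and we need to bound the negative ones.

Let $Y_i$ contain $(y,\dn1)$ with $y\notin\partial W$. For each $x\neq a$, the complex $D_i$ contains the outgoing direction from $\dn1$ towards $\dn x$. Over the initial vertex of the $x$-edge entering $y$, it contains the incoming direction from $\dn x$ towards $\dn1$. These $2(n-1)$ directions lie in distinct simply connected components of $X(\D)$. Hence the excess is non-negative.

If $Y_i$ is not simply connected then $\kappa_i\geqslant-2\chi(Y_i)\geqslant0$. Suppose that it is simply connected. Then so are all components of $D_i$. For outgoing and limit directions this follows from the covering property. For incoming ones it holds because their fundamental groups inject into $G$. So $\kappa_i\geqslant-1$, with equality only if $D_i$ is connected.

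In that case we claim that $D_i\to Y_i$ is injective. Only incoming directions need an argument. By Lemma~\ref{cover} we can identify $D_i$ with a finite subcomplex $Y'\subseteq W(M)$, via $q\mapsto q\tau$ for some track $\tau$. The map onto $Y_i$ becomes $q\mapsto q\pi(\tau)$. Since $Y_i$ is simply connected, the same lemma gives $m\in\pi(\tau)$ such that this map makes the same identifications as $q\mapsto qm$. So $Y_i\cong Y'm$, and Lemma~\ref{fold} proves the claim.

Thus if $\kappa_i=-1$, all cells of $Y_i$ have degree $1$. The degree of a cell is at most that of its faces, so $Y_i$ is a whole component of $\overline Y$. It is disjoint from $Z$.

An endpoint of a hull is one of the points spanning it. So from any cell of $Y_i$ which is not a seed we can retrace the construction: from a vertex to an edge, from an edge to a 2-cell with a greater edge, and from a 2-cell to its greatest edge. This must end at a seed.

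A seed over a deep vertex, or over an edge ending at one, is joined through seeds to some $(y,\dn1)$ with $y\notin\partial W$. So our seed is one of the $O(|\partial W|)$ others.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $u$ and $v$ be non-empty words which begin with different letters, and suppose that neither is a suffix of the other. Then the left divisibility problem and the word problem for $M=\langle\Sigma\mid u=v\rangle$ are decidable, uniformly in the presentation.
\end{thm}
\begin{proof}
By left cancellativity it is enough to decide whether a letter $x$ divides a word $w$. Quotients can then be found by search, and two words are equal in $M$ exactly when dividing one by the other leaves the empty word. Divisibility can be confirmed by enumerating derivations. So we need a checkable certificate which exists exactly when it fails.

Suppose that $x$ does not divide $w$, and let $F$ be the track of $\dn w$ containing $(1,x)$. If $F$ is finite, let $(P,x')$ be the last successor of $(1,x)$, where $P$ is the word read on the way. Then $w=PR$ in $M$, where $R$ is empty or begins with a letter incompatible with $x'$. The sequence of exits and a derivation of $w=PR$ form a certificate: they show that $Px'$ does not divide $w$, and hence, as in (T3), that $x$ does not.

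From now on $F$ is infinite. Its base $A$ is a proper subfilter of $\dn w$. Let $L$ be the track of $A$ with $w\in I_L$. It is live, based at $A$, infinite, and different from $F$.

\step1{We claim that $L$ and $F$ are periodic.}

Suppose that $L$ is not periodic. We may then build the tree with $\pi(L)=\dn w$. The route from $\dn x$ to $\dn w$ descends along $F$ and jumps along $L$, so $\dn x$ lies in the incoming direction $L$ at $\dn w$.

Take $\ell\geqslant|w|$, a final position $W$, and a deep vertex $y$. The component of $Y$ containing $(y,\dn1)$ also contains $(y',\dn w)$, where $w$ leads from $y'$ to $y$. The direction $L$ gives one more simply connected component than we counted in Lemma~\ref{count}. So this component of $Y$ has positive excess.

It follows that $|W|\leqslant c'|\partial W|$ for all final positions, with $c'$ independent of $W$. By \eqref{growth} and induction over positions this holds for $X$. But $\partial X$ is empty.

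So $L$ is periodic. By the covering property $\pi_1(X(\Omega),A)$ is infinite. Suppose that $F$ is not periodic. Then its component in $X(\D)$ is simply connected and contains infinitely many outgoing directions at $A$. Each of them contains a principal filter. So for large $\ell$ every $K_y$ contains $A$ and meets three of them, including $F$.

Let $k_i$ be the number of components of $D_i$ lying over the component of $F$. By Lemma~\ref{inj} the vertices $(y,F)$ lie in distinct components. So the sum of the $k_i$, over those $Y_i$ which contain some $(y,A)$, is at least $|W|$.

If such a $Y_i$ is not simply connected, its excess is at least $k_i$. If it is, then $k_i\geqslant3$ by the covering property, and its excess is at least $k_i-2\geqslant k_i/3$. We again get $|W|\leqslant c'|\partial W|$, and the same contradiction.

\step2{Let $O$ be the component of $A$ in $X(\Omega)$, and $H=\pi_1(O)$. We claim that every finitely generated subgroup of $H$ lies in a finitely generated $J\leqslant H$ with $b_1^{(2)}(J)<1$.}

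For complexes mapping to $O$ we use homology with coefficients in the von Neumann algebra of $H$, and write $b_i$ for its dimension. This dimension is additive and compatible with induction of groups. For a direct limit of finite-dimensional modules $V_i$ it equals $\sup_i\inf_j\dim\operatorname{im}(V_i\to V_j)$. See \cite[Chapter 6]{Lu}.

We prove the following by induction over positions.
\begin{enumerate}
\item[(a)] $b_2(O_W)=0$.
\item[(b)] $b_1(O_W)\leqslant c\,|\partial W|$.
\item[(c)] For each finite $Z\subseteq O_W$ and $\varepsilon>0$, the inclusion extends to a map $Z^+\to O_W$ from a finite complex $Z^+\supseteq Z$ with $b_1(Z^+)\leqslant b_1(O_W)+\varepsilon$.
\end{enumerate}

If $W$ is final then $O_W$ collapses to a graph. This gives (a), and saturating $Z$ gives (c). Moreover $b_1(O_W)$ is the supremum of $-\chi(Z)$ over the finite saturated $Z$ without simply connected components. Since $\kappa_i\geqslant-2\chi(Y_i)$, Lemma~\ref{count} gives (b).

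Now suppose that the statements hold for all $W_m$, and write $O_m=O_{W_m}$. For a component of $O_W$, let $H'$ be its fundamental group and $N\leqslant H'$ the kernel of the cocycle. If $N=H'$ then the cover is trivial over this component.

For (a) we argue as Cheeger and Gromov~\cite{CG}. Suppose that a finite subcomplex of the component has $b_2>0$. If $N=H'$ it lifts to some $O_m$, which is impossible. Otherwise consider the $\ell^2$ 2-cycles on its preimage in the universal cover, and restrict them to the cells over $W_m$. Computing the trace of the projection onto cycles shows that the $N$-dimension of the restrictions grows linearly in $m$. Their boundaries are supported on a bounded number of $N$-orbits of edges. So $b_2(O_m)>0$ for large $m$, a contradiction.

For (b) and (c) we use the exact sequence of chain complexes
\[0\to C_*(O_m)\xrightarrow{\,1-t\,}C_*(O_{m+1})\to C_*(O_W)\to0 .\]
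By (a), the image of $H_1(O_{m+1})$ in $H_1(O_W)$ has dimension $b_1(O_{m+1})-b_1(O_m)$. These images increase to the image of $H_1(O_{\widehat W})$, whose cokernel is the kernel of $1-t$ on $H_0(O_{\widehat W})$.

That cokernel has dimension zero on every component. If $N=H'$ then $1-t$ is injective. If $N$ is infinite then $H_0$ has dimension zero. In the remaining case $H'$ is virtually cyclic, and $H_1$ itself has dimension zero. So $b_1(O_W)=\lim b_1(O_m)/m$, and (b) follows from \eqref{growth}.

For (c) take a finite $E\subseteq O_0$ containing the preimage of $Z$. We can arrange that the cokernel of $H_1(E)\to H_1(O_0)$ and the kernel of $H_0(E)\to H_0(O_0)$ have dimension at most $\varepsilon/3$. Apply (c) to $E\cup tE\subseteq O_1$ with $\varepsilon/3$, and in the resulting complex identify $E$ with $tE$. We get a complex $Z^+\supseteq Z$ mapping to $O_W$, with an exact sequence as above. Comparing the two long exact sequences gives $b_1(Z^+)\leqslant b_1(O_W)+\varepsilon$.

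Finally take $W=X$, so that $b_1(O)=0$. Apply (c) to a finite connected $Z$ carrying the given subgroup. We obtain a connected $Z^+$ with $b_1(Z^+)<1$. The image $J$ of $\pi_1(Z^+)$ satisfies $b_1^{(2)}(J)\leqslant b_1(Z^+)$, which proves the claim.

\step3{We claim that there is a finite closed graph $\Gamma$, immersed in $X$ and with a base vertex $o$, such that
\begin{enumerate}
\item[(i)] the words $x$ and $w$, read from $o$, leave $\Gamma$ by exits with infinite sequences of successors;
\item[(ii)] after attaching a 2-cell along $u'v'^{-1}$ at every vertex left by both $a$ and $b$, the lifts of these sequences to the universal cover, from a common lift of $o$, are disjoint.
\end{enumerate}}

Read $x$ and $w$ until they leave $A$, and then follow the successors. By Step 1 this traces two directed lassos in $O$, starting at $A$. Each of them unwinds to a ray whose prefixes generate the filter $A$. Let $J$ be given by Step 2 and contain their two loops.

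By Lemma~\ref{cover} each of finitely many generators of $J$ has the form $pq^{-1}$. Extending $p$ and $q$ on the right, we may assume that $q$ runs along the first lasso. Let $\Gamma_0$ be the wedge of the two lassos, together with a directed path spelling $p$ from the base vertex to the first lasso for each generator. Then $\pi_1(\Gamma_0)$ maps onto $J$. From every vertex there starts a directed ray generating the filter to which that vertex maps.

We now perform Stephen's procedure~\cite{St}. We fold edges, identifying 2-cells with the same boundary. Whenever one of $u,v$ can be read from a vertex, we attach a path and a 2-cell making the other one readable. Doing this fairly gives finite folded complexes $\Gamma_k\to O$, with $\pi_1$-surjective maps between them and with an edge leaving every vertex.

In the limit $\Gamma_\infty$, all words in the filter of a vertex can be read from that vertex, since they divide prefixes of its ray. So every loop is homotopic to some $pq^{-1}$. If this is trivial in $H$ then $pz=qz\in A$ for some $z$, and a derivation contracts the loop in $\Gamma_\infty$. Hence $\pi_1(\Gamma_\infty)=J$.

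For large $k$ we thus have $b_1(\Gamma_k)<1$, and so the integer $\chi(\Gamma_k)$ is non-negative. Count every edge and 2-cell at its initial vertex. A vertex is left by at least one edge, and carries at most one 2-cell, which needs two such edges. So no vertex contributes positively to $\chi(\Gamma_k)$, and all must contribute zero.

Hence every vertex left by both $a$ and $b$ carries a 2-cell, and by construction $u$ and $v$ can be read from it. The 1-skeleton $\Gamma$ of $\Gamma_k$ is therefore closed. It satisfies (i), since it contains the lassos and edges missing in $O$ are missing in $\Gamma$.

Suppose that (ii) fails. Then there are exits $(p,x')\in F$ and $(q,x')\in L$ such that $pq^{-1}$ is a trivial loop in $O$. So $p^{-1}A=q^{-1}A$, and $pz=qz\in A$ for some $z$. The tracks $p^{-1}F$ and $q^{-1}L$ have the same base and share the exit $(1,x')$, so they are one track $\tau$. As $z\in A_\tau$, we get $F=p\tau=q\tau=L$, a contradiction.

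\step4{We claim that any graph $\Gamma$ as in Step 3 is a checkable certificate.}

Take the 1-skeleton of the universal cover in (ii), and add two vertices, each with a loop for every letter. Complete each exit of the first sequence by an edge to the first new vertex, and each exit of the second by an edge to the second. By the definition of successors the resulting graph is closed.

The words $x$ and $w$ lead to different new vertices, and neither can be left. By Lemma~\ref{words}(3), $x$ and $w$ are incompatible. In particular $x$ does not divide $w$.

All the conditions except (ii) can be checked by inspection, and (ii) holds if the sequences are already disjoint in $\Gamma$. Otherwise they reach a common cycle $g$, along paths $P$ and $Q$ ending at the same exit. Then (ii) says that $\gamma=Q^{-1}P$ is not a power of $g$ in the fundamental group of the 2-complex $Z$ built from $\Gamma$.

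We decide this for loops $\gamma,g$ in $Z_W$ by induction over positions. If $W$ is final, the group is free. Otherwise let $\phi$ be the cocycle.
\begin{itemize}
\item If $\phi(g)\neq0$, then at most one exponent $k$ is possible, and we replace $(\gamma,g)$ by $(\gamma g^{-k},1)$.
\item If $\phi(g)=0\neq\phi(\gamma)$, then $\gamma$ is not a power of $g$.
\item If both values vanish, we lift the loops to some $Z_{W_m}$. By Lemma~\ref{inj} this does not change the answer.
\end{itemize}

Searching in parallel for a derivation and for a certificate now decides whether $x$ divides $w$.
\end{proof}

We now deduce the result of the title, using the compression of Adian and Oganesian~\cite{AO78,AO87}.

\begin{cor}
If neither of $u,v$ is a prefix or a suffix of the other, then $\langle\Sigma\mid u=v\rangle$ has decidable word problem.
\end{cor}
\begin{proof}
Let $i$ and $j$ be the lengths of the longest common prefix and suffix of $u$ and $v$. Both are less than $\min(|u|,|v|)$. Reversing all words if necessary, we assume that $i\leqslant j$. Words of length at most $i$ are equal only to themselves. For a longer word $P$, let $P^\sharp$ be the sequence of its subwords of length $i+1$, regarded as a word over $\Sigma^{i+1}$.

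The words $u$ and $v$ agree in their first $i$ and in their last $i$ letters. So the applications of $u=v$ to $P$ correspond exactly to the applications of $u^\sharp=v^\sharp$ to $P^\sharp$. The words $u^\sharp,v^\sharp$ begin with different letters. Their longest common suffix has length $j-i$, which is less than the length of either. Theorem~\ref{main} therefore applies to $\langle\Sigma^{i+1}\mid u^\sharp=v^\sharp\rangle$.
\end{proof}

Combining the theorem with the reduction quoted in the introduction, we also get the following.

\begin{cor}
The word problem is decidable for all one-relation monoids if and only if it is decidable for all monoids $\langle a,b\mid Rv=v\rangle$ in which $R$ and $v$ begin with different letters.
\end{cor}

Our proof does not extend to these. Statement \eqref{pos} fails for them, and in Lemma~\ref{count} a circle of incoming directions may then lie over a simply connected component.

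\end{document}
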